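# Contraction of volumes, rank, and the Adams filtration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strictly area-decreasing maps between unit spheres are null-homotopic. Gromov asked how contraction of $k$-dimensional volumes restricts the homotopy class of a map. We show that a map from $S^m$ with small $k$-dilation has mod $p$ Adams filtration greater than $s$ whenever $p^s(k-1)<m$. Hence every nonzero stable class in $\pi_{n+d}(S^n)$ has $k$-dilation bounded below for $k\le c_dn$. For filtration one the exponent is sharp at every prime. We also prove two conjectures of Guth: the least rank of a homotopically nontrivial $C^1$ map $S^{n+1}\to S^n$ is $\lfloor (n+3)/2\rfloor$.

## 1. Introduction

For a Lipschitz map $F$ between Riemannian manifolds, put
$$\operatorname{Dil}_kF=\operatorname{ess\,sup}|\Lambda^kdF|,\qquad \operatorname{rank}F=\operatorname{ess\,sup}\operatorname{rank}dF .$$
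Spheres carry the unit round metric, and $m\ge2$ throughout.

### Known results

Tsui and Wang [TW] proved by mean curvature flow that maps $S^m\to S^n$ with $\operatorname{Dil}_2<1$ are null-homotopic. Savas-Halilaj and Smoczyk [SS] extended this to much weaker curvature assumptions. They also pointed out that, by examples of Guth, the analogous statement for $3$-volumes is false. Gromov [Gr] posed the general problem of relating $\operatorname{Dil}_k$ to the homotopy class, and he bounded the Hopf invariant using differential forms.

For torsion classes and $k\ge 3$, the best results are due to Guth [Gu]:

* If $m>n$ and $k>(m+1)/2$, every class in $\pi_m(S^n)$ has representatives of arbitrarily small $k$-dilation. Suitable iterated suspensions allow smaller $k$.
* If $k\le(m+1)/2$, a class detected by a Steenrod square has $k$-dilation bounded below.

The second result applies only when $m-n\in\{1,3,7\}$. The other stems and the odd primes remained open; see [Ch, §1].

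Guth also conjectured that the least rank of an essential $C^1$ map $S^{n+1}\to S^n$ is $\lfloor (n+3)/2\rfloor$. The lower and upper bounds are Conjectures 1 and 2 in [GHP]. He proved the lower bound for even $n$ and for $n=3$. Goldstein, Hajłasz and Pankka [GHP], building on Kaufman [Ka] and Wenger–Young [WY], constructed essential maps of rank $n-1$ for $n\ge4$. They left open whether rank $n-2$ is ever possible.

### New results

Write $\operatorname{AF}_p(F)$ for the mod $p$ Adams filtration of the stable class of $F$. Thus $\operatorname{AF}_p(F)\ge s$ means that $F$ is stably a composite of $s$ maps, each zero in mod $p$ homology.

**Theorem A.** *Let $N$ be a closed Riemannian manifold, $p$ a prime, $s\ge0$ and $k,\rho\ge1$.*

*(a) If $p^s(k-1)<m$, there is $\varepsilon>0$ such that every Lipschitz map $F:S^m\to N$ with $\operatorname{Dil}_kF<\varepsilon$ has $\operatorname{AF}_p(F)>s$.*

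*(b) If $p^s(\rho-1)<m-1$, every Lipschitz map $F:S^m\to N$ of rank at most $\rho$ has $\operatorname{AF}_p(F)>s$.*

The case $p^s=2$ of (a) recovers Guth's lower bound in its sharp range. The general case gives an analogue of the area-decreasing theorem for every $k$.

**Corollary B.** *Let $m=n+d$ with $1\le d\le n-2$, and suppose $k-1<2^{-(d+3)/2}m$. Then every Lipschitz map $S^m\to S^n$ of sufficiently small $k$-dilation is null-homotopic.*

Two constructions complement these bounds.

**Theorem C.** *If $m>n$ and $2\rho>m$, every map $S^m\to S^n$ is homotopic to a $C^1$ map whose derivative has rank at most $\rho$ everywhere.*

The generator of $\pi_{n+1}(S^n)=\mathbb Z/2$ has $\operatorname{AF}_2=1$. Theorems A(b) and C therefore give both of Guth's conjectures.

**Corollary D.** *For $n\ge3$, the least rank of a homotopically nontrivial map $S^{n+1}\to S^n$ is $\lfloor (n+3)/2\rfloor$, both among $C^1$ maps and among Lipschitz maps.*

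**Theorem E.** *Let $p$ be odd and $n<m\le 2n-2$. If $p(k-2)\ge m-1$, every class of $p$-power order in $\pi_m(S^n)$ has Lipschitz representatives of arbitrarily small $k$-dilation.*

Consider the stable class $\alpha_1$ of order $p$ in stem $2p-3$, which has filtration one. Its $k$-dilation is bounded below for $k\le\frac{m-1}p+1$, and can be arbitrarily small for $k\ge\frac{m-1}p+2$. At most one value of $k$ is undecided, and none if $p\mid m-1$.

Finally, low rank is much more restrictive than small dilation.

**Proposition F.** *A Lipschitz map $F:S^m\to S^n$ of rank at most $\rho$ has $\operatorname{AF}_p(F)\ge\lfloor n/(\rho+1)\rfloor$ for all $p$.*

Thus $\alpha_1$ requires rank greater than $n/2-1$, although its $k$-dilation can be made small for $k$ near $n/p$.

I do not know whether the exponent $p^s$ in Theorem A(a) is optimal for $s\ge2$. That theorem also says nothing about stably trivial classes.

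### Method

Guth's lower bound uses $F\times F$. We use all powers of $F$ up to the $r$-th, discretizing the factors by independent random grids. This shows that the homological invariants of $\Sigma F$ of degree at most $r$, in the sense of Goodwillie calculus, vanish (§2). We then show that degree $p^s$ suffices to detect Adams filtration $s$ (§3). Related links between polynomial degree and filtration appear in work of Podkorytov [Po] and Kuhn [Ku]. Sections 4–6 prove Theorems C and E and Proposition F.

## 2. Small dilation kills polynomial invariants

Put $K=S^m$ and fix $r\ge1$. Let $\mathcal E$ be the category of the sets $\{1,\dots,i\}$, $1\le i\le r$, and surjections. A based space $W$ gives a contravariant $\mathcal E$-diagram $i\mapsto W^{\wedge i}$. Let $\mathbf C_W$ be its diagram of reduced integral chain complexes. Brackets $[-,-]$ denote morphisms in the derived category of such diagrams.

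Arone [Ar] (see also [AK]) proved that the universal $r$-excisive approximation of the functor $W\mapsto\Sigma^\infty\operatorname{Map}_*(K,W)$ is
$$P_r(W)=\operatorname{Nat}_{\mathcal E}(K^{\wedge\bullet},\Sigma^\infty W^{\wedge\bullet}).$$
The comparison map sends $f$ to $f^{\wedge\bullet}$.

Triangulate $K$ with ordered vertices, one of which is the base point, and give $K^i$ the product triangulation. Then $K^{\wedge\bullet}$ is a finite free cell complex of diagrams. Its generating cells at level $i$ are the $\Sigma_i$-orbits of simplices outside the fat diagonal $\Delta$. Consequently
$$H_1(P_r(W);\mathbb Z)=[\Sigma\mathbf C_K,\mathbf C_W].$$

**Lemma 2.1.** *If a diagram $A$ satisfies $H_tA(i)=0$ for all $i\le r$ and $t\ge m+i$, then $[\Sigma\mathbf C_K,A]=0$.*

*Proof.* Filter $\mathbf C_K$ by the level of its generating cells. The $i$-th quotient contributes the derived $\Sigma_i$-maps from $\Sigma\tilde C_*(K^{\wedge i}/\Delta)$ to $A(i)$.

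The space $K^{\wedge i}/\Delta$ is the one-point compactification of the configuration space of $i$ points in $\mathbb R^m$. That configuration space has no cohomology above degree $(i-1)(m-1)$. By duality, $\tilde H_t(K^{\wedge i}/\Delta)=0$ for $t<m+i-1$. So the source has homology only in degrees $\ge m+i$ and the target only in smaller degrees. All such maps vanish. ∎

A based map $F:K\to N$ defines a loop in $\operatorname{Map}_*(K,\Sigma N)$, adjoint to $\Sigma F$. Let $\xi_F\in H_1(P_r(\Sigma N);\mathbb Z)$ be the Hurewicz image of this loop. As a morphism $\Sigma\mathbf C_K\to\mathbf C_{\Sigma N}$, it is induced by $\Sigma F^{\wedge i}$ followed by
$$e:\Sigma N^{\wedge i}\to(\Sigma N)^{\wedge i},\qquad (u;y_1,\dots,y_i)\mapsto((u,y_1),\dots,(u,y_i)).$$

**Proposition 2.2.** *For a suitable choice of base point, $\xi_F=0$ in each of the following cases:*

*(a) $r(k-1)<m$ and $\operatorname{Dil}_kF<\varepsilon(m,r,N)$;*

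*(b) $r(\rho-1)<m-1$ and $\operatorname{rank}F\le\rho$.*

*Proof.* Embed $N$ in $\mathbb R^L$, and rescale so that its $2\sqrt L$-neighbourhood retracts onto it. This changes dilations by a bounded factor.

Use a fixed smooth triangulation of $K$, moved by a generic rotation. By Fubini's theorem, at almost every point $(x_1,\dots,x_i)$ of every simplex of $K^i$, $i\le r$, the derivatives $dF(x_j)$ exist and satisfy the assumed bound.

Translate so that $F(*)=0$. Let $Y$ be the union of the closed unit lattice cubes that meet $N$. Since $N$ is a retract of $Y$, it suffices to treat $F:K\to Y$.

**Step 1: random grids.** Fix a set $J$ of $r(L+3)$ labels. Choose independent uniform random numbers
$$c_{\lambda,a}\in[\tfrac14,\tfrac34],\qquad \lambda\in J,\quad 1\le a\le L.$$
A *system* in $i$ variables is a set $T$ of triples $(j,\lambda,a)$, with $j\le i$, whose pairs $(\lambda,a)$ are distinct. Its equations are
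$$F_a(x_j)\in c_{\lambda,a}+\mathbb Z,\qquad (j,\lambda,a)\in T.$$
Let $b_j$ be the number of triples with first entry $j$. Call $(b_1,\dots,b_i)$, and also $T$, *heavy* if

* all $b_j\ge k$, in case (a);
* some $b_j>\rho$, in case (b).

On a $t$-simplex $\sigma$ of $K^i$, consider the Lipschitz map $G=(F_a(x_j))_{(j,\lambda,a)\in T}:\sigma\to\mathbb R^T$. The probability that $T$ has a solution in $\sigma$ is at most $2^{|T|}\operatorname{vol}G(\sigma)$. This is zero if $|T|>t$. If $|T|=t$, the area formula gives
$$\operatorname{vol}G(\sigma)\le C\int_\sigma\prod_{j=1}^i|\Lambda^{b_j}dF(x_j)|.$$
For heavy $T$ the integral vanishes in case (b). In case (a) it is at most $C\varepsilon$ for small $\varepsilon$, since $|\Lambda^bdF|\le|\Lambda^kdF|^{b/k}$ for $b\ge k$.

The number of pairs $(\sigma,T)$ depends only on $m,r,L$. So for small $\varepsilon$ we can fix the $c_{\lambda,a}$ with the following property:

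$(*)$ No system with $|T|>t$, and no heavy system with $|T|=t$, has a solution in a closed $t$-simplex.

By compactness there is $\delta\in(0,\frac14)$ such that $(*)$ also holds for solutions with error at most $\delta$.

**Step 2: simultaneous cellular approximation.** Let $\theta_c:\mathbb R\to\mathbb R$ commute with integer translations, equal $0$ on $[0,c-\delta]$, equal $1$ on $[c+\delta,1]$, and be linear in between. The map $\theta_\lambda=\prod_a\theta_{c_{\lambda,a}}$ preserves every closed lattice cube of every dimension.

For nonempty $S\subset J$ define
$$Y_S=\bigcup_{\text{cubes }\kappa\subset Y}\kappa^S\subset Y^S,\qquad f_S=(\theta_\lambda F)_{\lambda\in S}:K\to Y_S .$$
The space $Y_S$ is a cubical complex. Linear homotopies show that the diagonal $Y\to Y_S$ is a based homotopy equivalence, and that $f_S$ is homotopic to $F$ followed by this diagonal. The latter homotopies commute with the projections $Y_S\to Y_{S'}$ for $S'\subset S$.

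Let $\mathcal G$ be the following category. Its objects are the tuples $\mathbf S=(S_1,\dots,S_i)$, $1\le i\le r$, of *pairwise disjoint* nonempty subsets of $J$. A morphism $\mathbf S\to\mathbf S'$ is a surjection $\varphi:\{1,\dots,i'\}\to\{1,\dots,i\}$ with $S'_j\subset S_{\varphi(j)}$ for all $j$. Let $q:\mathcal G\to\mathcal E^{op}$ forget the labels.

The spaces
$$Y(\mathbf S)=Y_{S_1}\wedge\dots\wedge Y_{S_i}$$
form a $\mathcal G$-diagram equivalent to $q^*Y^{\wedge\bullet}$. By disjointness, its structure maps are induced by coordinate projections. In particular they are cellular.

Call a product cell $\kappa_1\times\dots\times\kappa_i$ heavy if $(\dim\kappa_1,\dots,\dim\kappa_i)$ is heavy. The cells that are not heavy form a diagram of subcomplexes $B(\mathbf S)\subset Y(\mathbf S)$.

The dimension of the open cube containing $f_S(x)$ is the number of pairs $(\lambda,a)$, $\lambda\in S$, such that $F_a(x)$ has distance less than $\delta$ from $c_{\lambda,a}+\mathbb Z$. By $(*)$, the natural map
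$$f_{S_1}\wedge\dots\wedge f_{S_i}:K^{\wedge i}\to Y(\mathbf S)$$
therefore sends each $t$-simplex into the $t$-skeleton, missing every heavy open $t$-cell. So this map is cellular, and its cellular chain map takes values in $\tilde C_*B(\mathbf S)$. It follows that, in the derived category of $\mathcal G$-diagrams, $q^*\xi_F$ factors through the chain map induced by
$$e:\Sigma B(\mathbf S)\to\Sigma Y_{S_1}\wedge\dots\wedge\Sigma Y_{S_i}.$$

We claim that this map factors through a diagram $Z(\mathbf S)$ with no homology in degrees $\ge m+i$. In case (b), take $Z=\Sigma B$, which has dimension at most $i\rho+1<m+i$. In case (a), use reduced cones and put
$$Z(\mathbf S)=\bigwedge_{j=1}^i\Big(CY_{S_j}\big/Y_{S_j}^{(k-1)}\Big),$$
where the $(k-1)$-skeleton is collapsed in the base of the cone. Every point of $B(\mathbf S)$ has some coordinate in that skeleton. Hence the formula for $e$ defines a natural map $\Sigma B\to Z$, and collapsing the whole bases recovers $e$. Moreover
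$$Z(\mathbf S)\simeq\bigwedge_j\Sigma Y_{S_j}^{(k-1)},$$
and the right side has dimension at most $ik<m+i$. This proves the claim.

**Step 3: forgetting the labels.** Let $\mathcal P_i$ be the poset of $i$-tuples $\mathbf S$. It is the face poset of the $i$-fold deleted product of the simplex on $J$, so it is $(|J|-i-1)$-connected [BSS].

For a $\mathcal G$-diagram $A$ of chain complexes, put
$$RA(i)=\operatorname{holim}_{\mathcal P_i}A,$$
computed as the total cochain complex of $\mathcal P_i$ with coefficients in $A$. A surjection $\varphi$ gives a poset map $\varphi_*:\mathcal P_{i'}\to\mathcal P_i$ by taking unions, together with morphisms $\varphi_*\mathbf S'\to\mathbf S'$. These make $RA$ a contravariant $\mathcal E$-diagram. The functor $R$ preserves quasi-isomorphisms and upper bounds on homological degree.

By Step 2, the composite of $\xi_F$ with the natural map
$$\iota:\mathbf C_{\Sigma Y}\to Rq^*\mathbf C_{\Sigma Y}$$
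factors through $R\tilde C_*Z$. It vanishes by Lemma 2.1. So $\xi_F$ lifts to the homotopy fibre of $\iota$.

At level $i$, that fibre is the desuspension of the reduced cochain complex of $\mathcal P_i$ with coefficients in $\mathbf C_{\Sigma Y}(i)$. Its homology lies in degrees below $r(L+1)-(|J|-r)<0$. A second application of Lemma 2.1 gives $\xi_F=0$. ∎

## 3. Degree $p^s$ detects Adams filtration $s$

In this section spectra are $p$-local and bounded below, $\mathbb S$ is the sphere spectrum, and $H=H\mathbb F_p$.

Let $\Delta_p$ be the Tate diagonal [NS, §III.1]. Define $\Gamma E$ as the homotopy pullback of
$$E\xrightarrow{\ \Delta_p\ }(E^{\wedge p})^{tC_p}\longleftarrow(E^{\wedge p})^{hC_p}.$$
There is a natural cofibre sequence
$$(E^{\wedge p})_{hC_p}\to\Gamma E\xrightarrow{\ \gamma\ }E.\tag{3.1}$$
For $E=\mathbb S$, the map $\Delta_p$ factors through $\mathbb S^{hC_p}$ by definition. So $1\in\pi_0\mathbb S$ lifts to $\pi_0\Gamma\mathbb S$. By the Yoneda lemma, this lift gives a natural map of based spaces
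$$\omega:\Omega^\infty E\to\Omega^\infty\Gamma E,\qquad \gamma\omega\simeq\mathrm{id}.$$

**Lemma 3.1.** *Let $c\in H^j(E)$. If $j<0$, then $\gamma^*c=0$. If $p=2$ and $j=0$, then $Sq^2\gamma^*c=0$.*

*Proof.* Compose $\Delta_p$ with the map to $(\Sigma^{jp}H)^{tC_p}$ given by the $p$-th power of $c$. The result is the total Steenrod power of $c$ [NS, Theorem IV.1.15]. If $\chi\in H^{p-1}(C_p)$ is the Euler class of the reduced regular representation, the coefficient of $\chi^j$ is a unit multiple of $c$. For $p=2$ the full expression is $\sum_iSq^i(c)\chi^{j-i}$.

After pullback along $\gamma$, this class comes from homotopy fixed points. Hence the coefficients of all Tate classes of negative degree vanish. ∎

Let $\mathbb S=X_0\leftarrow X_1\leftarrow\cdots$ be a minimal Adams resolution, so that $X_1$ is the fibre of $\mathbb S\to H$. For $j\ge1$ put
$$V_j=\tau_{\ge1}X_j,\qquad G^j(E)=\operatorname{im}\big(\pi_1(V_j\wedge E)\to\pi_1E\big).$$
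Elements of $G^j(E)$ have Adams filtration at least $j$. Since $V_1=\tau_{\ge1}\mathbb S$, the group $G^1(E)$ is the kernel of the integral Hurewicz map.

The only class in stem one on the Adams $E_2$-page of the sphere is $h_1$, at $p=2$. Hence $\pi_1V_j=0$ unless $(p,j)=(2,1)$.

**Lemma 3.2.** *If $\alpha\in\pi_1E$ and $\omega_*\alpha\in G^j(\Gamma E)$, then $\alpha\in G^{j+1}(E)$.*

*Proof.* Choose a lift $\beta\in\pi_1(V_j\wedge\Gamma E)$ of $\omega_*\alpha$. It suffices to find a map $A\to\Gamma E$ such that

1. $\beta$ comes from $\pi_1(V_j\wedge A)$, and
2. the composite $A\to E$ is zero in mod $p$ homology.

Indeed, $A\to E$ then lifts to $X_1\wedge E$. So $\alpha=\gamma_*\omega_*\alpha$ lifts to $V_j\wedge X_1\wedge E$. The map $V_j\wedge X_1\to\mathbb S$ has Adams filtration at least $j+1$, and its source has no homotopy below degree one. It therefore factors through $V_{j+1}$.

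If $\pi_1V_j=0$, let $A$ be the $(-1)$-skeleton of $\Gamma E$. Then (1) holds by connectivity, and (2) holds by Lemma 3.1.

Now let $(p,j)=(2,1)$. The bottom Postnikov map $V_1\to\Sigma H$ sends $\beta$ to a class $b\in H_0(\Gamma E;\mathbb F_2)$. We claim that $\gamma_*b=0$.

To see this, take any $c:E\to H$. Since $\pi_1H=0$, we have
$$(\Gamma c)_*\omega_*\alpha=\omega_*c_*\alpha=0.$$
So $(\Gamma c)_*\beta$ is the image of some $z\in H_2(\Gamma H;\mathbb Z)$ under the boundary map $\Sigma^{-1}H\mathbb Z_{(2)}\to V_1$. The composite of this boundary map with $V_1\to\Sigma H$ is $Sq^2$, the first $k$-invariant of the sphere. Writing $u\in H^0(H)$ for the fundamental class, Lemma 3.1 gives
$$\langle c,\gamma_*b\rangle=\langle\gamma^*u,(\Gamma c)_*b\rangle=\langle Sq^2\gamma^*u,z\rangle=0.$$
This proves the claim.

Let $B$ and $B'$ be the $0$-skeleton and the $(-1)$-skeleton of $\Gamma E$. By connectivity, $\beta$ lifts to $\pi_1(V_1\wedge B)$. The image of this lift in $\pi_1(V_1\wedge B/B')$ is a mod $2$ cellular cycle representing $b$. Lift that cycle to an integral chain $\mathbb S\to B/B'$, and let $A$ be the homotopy pullback of $B\to B/B'\leftarrow\mathbb S$.

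Then (1) holds by construction. The spectrum $A$ is $B'$ with one $0$-cell attached, and that cell carries $b$. So (2) follows from the claim and Lemma 3.1. ∎

**Proof of Theorem A.** Put $r=p^s$ and define
$$E_0(W)=\Sigma^{-m}\Sigma^\infty W_{(p)},\qquad E_{j+1}(W)=\Gamma E_j(W).$$
A smash product of $p$ functors that are each $a$-excisive is $pa$-excisive [Go]. By (3.1), $E_s$ is therefore $r$-excisive.

Stabilization and $\omega$ give natural based maps
$$\operatorname{Map}_*(K,W)\to\Omega^\infty E_0(W)\to\dots\to\Omega^\infty E_s(W).$$
By the universal property of $P_r$, the adjoint $\Sigma^\infty\operatorname{Map}_*(K,W)\to E_s(W)$ factors through $P_r(W)$.

Take $W=\Sigma N$, and let $\alpha_j\in\pi_1E_j(W)$ be the image of the loop adjoint to $\Sigma F$. Then $\alpha_0$ is the stable class of $F$, and $\alpha_{j+1}=\omega_*\alpha_j$. By Proposition 2.2, $\alpha_s$ has zero Hurewicz image, so $\alpha_s\in G^1$. Applying Lemma 3.2 $s$ times gives $\alpha_0\in G^{s+1}$. ∎

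**Proof of Corollary B.** The group $\pi_{n+d}(S^n)$ is finite and stable. A nonzero element survives localization at some prime $p$. By the Adams vanishing line [Ra, Theorem 3.4.5], its filtration $s$ at that prime is at most $(d+3)/(2p-2)$. Since $p\le2^{p-1}$, we get $p^s\le2^{(d+3)/2}$. Now apply Theorem A(a) to each of the finitely many classes. ∎

## 4. $C^1$ maps of low rank

We prove Theorem C. We may assume $\rho<n$, so that
$$3\le\rho<n<m\le2\rho-1 .$$

The plan is to replace each $j$-cube of the target, for $j>\rho$, by discs of dimension *greater* than $j$. This is a truncated version of the Edwards–Walsh construction from dimension theory [Wa]. The extra dimensions leave room for a self-similar iteration of the kind used in [Ka, WY, GHP].

We use Freudenthal's theorem in the following form. For a $(\rho-1)$-connected space, the map $\pi_t\to\pi^s_t$ is bijective for $t<m$ and onto for $t=m$.

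### 4.1 Smooth maps into cell complexes

Let $X$ be obtained from a finite lattice cubical complex $Q$ by successively attaching finitely many discs. Call a map from a manifold to $X$ *smooth* if near each point it is either

* a smooth map to Euclidean space with image in $Q$, or
* a smooth map to one of the closed discs, followed by its characteristic map.

We require all attaching maps to be smooth. Fix a smooth radial homotopy $h_u$ of the unit disc, relative to its boundary, with $h_0=\mathrm{id}$ and $h_1(x)=x/|x|$ for $|x|\ge\frac12$.

**Lemma 4.1.** *Let $f$ be a continuous map from a manifold without boundary to $X$ that is smooth outside a compact set. Then $f$ can be made smooth by a compactly supported homotopy.*

*Proof.* Suppose first that $X=Q$. Take a smooth coordinatewise rounding map $\theta$ that preserves cubes and sends a neighbourhood of $Q$ into $Q$. Use the linear homotopy, with a cutoff, to replace $f$ by $\theta f$ near the compact set. Then mollify $f$ inside this expression.

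Now let $X=X'\cup D$. Mollify in the interior of $D$, so that the remaining non-smooth set is disjoint from the preimage of the closed half-size disc. Applying $h_u$ with a cutoff pushes a neighbourhood of that set into $X'$, and preserves smoothness elsewhere. Since the attaching map of $D$ is smooth, induction applies on this neighbourhood. ∎

### 4.2 The complexes $X(U)$

Let $U$ range over finite cubical complexes of dimension at most $n$ in Euclidean lattices of any mesh. Identify each $j$-cube with $I^j$, keeping the order of the coordinates. We construct spaces $X(I^j)$ and maps $\pi:X(I^j)\to I^j$, compatibly with face inclusions. Gluing then defines $\pi:X(U)\to U$.

For $j\le\rho$, put $X(I^j)=I^j$. For $j>\rho$, we shall obtain $X(I^j)$ from $X(\partial I^j)$ by attaching finitely many discs of dimensions $t=j+1,\dots,m$, in this order. By convexity, $\pi$ extends smoothly over each disc. Thus $X(U)$ is $U^{(\rho)}$ with discs of dimension at least $\rho+2$ attached. It is $(\rho-1)$-connected whenever $U$ is.

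Let $C(U)$ be the mapping cone of $\pi$, and put $B_j=C(I^j)/C(\partial I^j)$. For $j\le\rho$ this space is contractible. For $j>\rho$ it is $S^j$ with cells of dimension at least $j+2$ attached. We shall arrange that
$$\pi_t^sB_j=0\qquad(j<t\le m).\tag{4.1}$$

Suppose (4.1) holds for all $j\le\dim U$. In total degrees at most $m$, the spectral sequence of the skeletal filtration of $U$ then reduces to the cellular chain complex of $(U,U^{(\rho)})$. Hence
$$\pi^s_tC(U)\cong H_t(U,U^{(\rho)})\qquad(t\le m).\tag{4.2}$$

We arrange (4.1) by induction on $j$, and then on $t$. At every stage $C(I^j)\simeq\Sigma X(I^j)$. Consider the maps
$$\pi_{t-1}X(I^j)\to\pi_t^sC(I^j)\to\pi_t^sB_j.$$
The first is onto by Freudenthal's theorem. The second is onto because $\pi^s_{t-1}C(\partial I^j)=0$ by (4.2). Attach $t$-discs along smooth lifts of a finite generating set of $\pi^s_tB_j$. This kills that group and leaves the lower ones unchanged, which completes the construction.

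Formula (4.2), Freudenthal's theorem and the exact sequence of the mapping cone give three consequences.

**(i)** If $U$ is a subdivided cube, then $\pi_tX(U)=0$ for $\rho<t<m$.

**(ii)** The map $\pi_mX(\partial I^{n+1})\to\pi_m(\partial I^{n+1})$ is onto.

**(iii)** The group $\pi_t^sX(\partial I^j)$ is finite for $\rho<j\le t<m$, since it injects into $\pi_t^sS^{j-1}$.

### 4.3 Subdivision

A $t$-disc attached over a $j$-cube has *type* $\tau=(j,t)$. Order types lexicographically. Let $X_{\le\tau}(U)$ be the union of $U^{(\rho)}$ and the discs of type at most $\tau$, and define $X_{<\tau}(U)$ likewise. Let $U_M$ be the subdivision of $U$ that cuts each edge into $M$ parts.

**Lemma 4.2.** *For large $M$ there are maps $\psi:X(U)\to X(U_M)$, defined on standard cubes compatibly with faces and equal to the identity on $U^{(\rho)}$, with the following property.*

*On each disc of type $\tau$, the map $\psi$ is smooth. On finitely many disjoint balls in that disc, it is a map of derivative at most $M/2$ to a unit disc of type $\tau$, followed by the characteristic map. On the closure of the remainder it is a smooth map into $X_{<\tau}(U_M)$.*

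*Proof.* We induct on $\tau=(j,t)$. Let $D_*$ be the cellular chain complex of $(X(I^j),X(\partial I^j))$, and let $e$ be a disc of type $\tau$.

By (i), $\pi_{t-1}X_{\le\tau}(I^j_M)=0$. So the map already defined on $\partial e$ extends to a map $e\to X_{\le\tau}(I^j_M)$. By the relative Hurewicz theorem, its class lies in
$$\pi_t\big(X_{\le\tau}(I^j_M),X_{<\tau}(I^j_M)\big)=\bigoplus_\kappa D_t ,$$
where $\kappa$ runs over the $M^j$ top-dimensional cubes. Call its components $\psi_\kappa(e)$.

We claim that the extension can be chosen so that these components lie in a finite subset of $D_t$ independent of $M$ and $\kappa$. We have $\partial\psi_\kappa(e)=\psi_\kappa(\partial e)$. By the same claim in degree $t-1$, the components therefore lie in a fixed finite set of cosets of the cycle group
$$Z_t=H_t\big(X_{\le\tau}(I^j),X(\partial I^j)\big).$$
The image of $\pi_tX_{\le\tau}(I^j)\to Z_t$ has finite index. This follows from Freudenthal's theorem, from (iii) in degree $t-1$, and from the rational equivalence of stable homotopy with homology. We may change the extension by adding, for each $\kappa$, a sphere in $X_{\le\tau}(\kappa)$. This reduces every component to one of finitely many fixed representatives, and proves the claim.

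The class of $\psi|_e$ is thus a sum of at most $CM^j$ signed discs, with $C$ independent of $M$. Choose that many disjoint balls of radius $cM^{-j/t}$ in $e$. Map each ball to its disc by a similarity of the correct orientation, followed by $h_1$.

These balls account for the whole relative homotopy class. Hence the map extends over their complement with values in $X_{<\tau}(I^j_M)$ and with the prescribed values on $\partial e$. Make this extension radially constant near all the boundary spheres, and smooth it by Lemma 4.1.

Since $j<t\le m$, the derivative on the balls is at most $C'M^{1-1/m}$, with $C'$ independent of $M$. For large $M$ this is at most $M/2$. ∎

### 4.4 The limit

Fix such an $M$, and put
$$F_l=\pi\psi^l:X(U)\to X(U_{M^l})\to U .$$
The points $F_l(x)$ and $F_{l+1}(x)$ lie in a common cube of $U_{M^l}$. So $F_l$ converges uniformly to a map $F_\infty$. This map sends $X(\kappa)$ into $\kappa$ for every cube $\kappa$ of $U$, and is therefore linearly homotopic to $\pi$.

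Regard $F_l$ as a smooth map on each of the finitely many discs over the standard unit cubes. Let $x_l(\tau)$ be the supremum, over the discs of type $\tau$, of
$$\|dF_{l+1}-dF_l\|+s_{\rho+1}(dF_l),$$
where $s_{\rho+1}$ is the $(\rho+1)$-st largest singular value. We claim that
$$x_{l+1}(\tau)\le\max\Big\{\tfrac12x_l(\tau),\ C\max_{\tau'<\tau}x_l(\tau')\Big\},\tag{4.3}$$
with $C$ independent of $l$.

Write $F_{l+1}=F_l\circ\psi$, where $F_l$ now refers to the subdivided cube. Recall that $s_{\rho+1}(AB)\le s_{\rho+1}(A)\|B\|$.

* On the balls of Lemma 4.2, $\psi$ expands by at most $M/2$, while $F_l$ over a small cube is a copy of the standard $F_l$ scaled by $1/M$. This gives the first term.
* The closure of the remainder is compact. There $\psi$ factors locally, with bounded derivative, through discs of lower type or through the $\rho$-skeleton. The discs give the second term.
* The skeleton contributes nothing. Every $F_l$ is the identity there, and a smooth map into a $\rho$-dimensional complex has rank at most $\rho$.

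This proves (4.3). Induction on $\tau$ now gives $x_l(\tau)=O(2^{-l})$. Hence $F_\infty$ is $C^1$, of rank at most $\rho$, on every closed disc.

By (ii) and Lemma 4.1, every class in $\pi_m(\partial I^{n+1})$ has the form $\pi\circ g$ with $g:S^m\to X(\partial I^{n+1})$ smooth. Then $F_\infty\circ g$ represents the same class. As a map to $\mathbb R^{n+1}$ it is $C^1$ and has rank at most $\rho$ everywhere. Composing with the radial projection to $S^n$ proves Theorem C. ∎

## 5. Small dilation at odd primes

We prove Theorem E. Put $d=m-n$ and $\ell=k-2$, so that $m\le p\ell+1$. We may assume that $k\le n$ and that the given class $\alpha\in\pi^s_d$ is nonzero. Then $d\ge2p-3$ by Serre's theorem.

Let $T$ be the $(p-1)$-excisive approximation of the identity functor of based spaces. There are natural maps $W\to TW\to\Omega^\infty\Sigma^\infty W$. We use two facts.

* If $W$ is $\ell$-connected and $\ell\ge1$, then $W\to TW$ is $(p\ell+1)$-connected [Go, Jo].
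* At an odd sphere, the $i$-th layer of the Goodwillie tower is $p$-locally trivial unless $i$ is a power of $p$ [AM].

By the second fact, $\alpha$ lifts to a map $S^{d+1}\to T(S^1)$.

**A local representative.** For a cubical complex $U$, put $\bar U=U\cup\operatorname{Cone}(U^{(\ell-1)})$, based at the cone point. The assembly map of $T$ gives natural maps
$$S^{d+1}\wedge U_+\to T(S^1)\wedge\bar U\to T(\Sigma\bar U).\tag{5.1}$$
If $U$ is a cube, then $\Sigma\bar U$ is $\ell$-connected.

By induction on $j\le n-1$, we lift (5.1) for $U=I^j$, up to homotopy, to a map into $\Sigma\overline{I^j}$. We choose the lifts and the homotopies compatibly with faces. This is possible because each step involves a single cell, of dimension $d+1+j\le m\le p\ell+1$. By simplicial approximation we may take the lifts to be Lipschitz.

Gluing these finitely many models over the unit cubes of $U=[0,M]^{n-1}$ gives a map
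$$g:S^{d+1}\wedge U_+\to\Sigma\bar U .$$
Its local Lipschitz constant is independent of $M$. Stably, and compatibly with subcomplexes of $U$, it is $\alpha$ smashed with the inclusion $U_+\to\bar U$.

Let $h:U\to I^{n-1}/\partial I^{n-1}$ be scaling by $1/M$. Since $\ell-1<n-1$, it has a Lipschitz extension to $\bar U$ that is constant on $\overline{\partial U}$. Fix a Lipschitz map $I^n/\partial I^n\to S^n$ of degree one. Composing it with $\Sigma h\circ g$ gives a map
$$G:[0,1]^{d+1}\times[0,M]^{n-1}\to S^n$$
that is constant on the boundary and represents $\alpha$.

**Its dilation.** The suspended cone in $\Sigma\bar U$ has dimension $\ell+1=k-1$. So $\Lambda^kdG=0$ almost everywhere on its preimage under $g$. Elsewhere, the suspension coordinate has derivative at most $C$, and the other coordinates have derivative at most $C/M$. Hence
$$\operatorname{Dil}_kG\le CM^{1-k}.$$

We finish with the folding trick from Guth's suspension construction [Gu]. Let $a\le b$ and $1\le\mu\le\sqrt{b/a}$. An $a\times b$ rectangle can be folded like a snake into a $C\mu a\times Cb/\mu$ rectangle, by an embedding whose local bi-Lipschitz constant is universal. At most $m$ such foldings embed our box in a cube of side $CM^{(n-1)/m}$.

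Rescale this cube into $S^m$, and extend $G$ by a constant. The resulting map represents $\alpha$, and its $k$-dilation is at most
$$CM^{k(n-1)/m}M^{1-k}=CM^{1-k(d+1)/m}.$$
Since $k(d+1)\ge kp>m$, this tends to $0$ as $M\to\infty$. ∎

## 6. Proof of Proposition F

We may assume $c=\lfloor n/(\rho+1)\rfloor\ge1$. Write
$$S^n=\mathbb R^n\cup\{\infty\},\qquad \mathbb R^n=\mathbb R^{n_1}\times\dots\times\mathbb R^{n_c},\qquad n_i>\rho.$$
Use the sup norm, and let $F_i$ be the components of $F$ where $F$ is finite.

Choose a fine triangulation of $S^m$, rotated as in §2 so that $F$ has rank at most $\rho$ on every simplex. Let $V$ be the union of the closed simplices that meet $F^{-1}([-2,2]^n)$. We may assume that $F$ is finite and oscillates by less than $1$ on each of them.

Let $A_i\subset V$ be the union of the simplices on which $|F_i|\ge1$ everywhere. The frontier of $V$ lies in $\bigcup_iA_i$. Therefore $F$, followed by the degree one collapse of $\{|y|\ge1\}$, factors as
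$$S^m\to\bigwedge_{i=1}^cV/A_i\xrightarrow{\ \bigwedge F_i\ }\bigwedge_{i=1}^cS^{n_i}.$$
Each map $F_i:V/A_i\to S^{n_i}$ sends the $n_i$-skeleton to a set of measure zero, so it is zero in reduced mod $p$ homology. Their smash product is thus a composite of $c$ maps, each zero in mod $p$ homology. ∎
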